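\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[round]{natbib}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\usepackage{tcolorbox}
\usepackage{hyperref}
\tcbset{boxsep=0mm,boxrule=0pt,colframe=white,arc=0mm,left=1mm,right=1mm}

\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\sech}{sech}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}

\title{Restarted Momentum Is Optimal on Riemannian Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to absolute constants, the best dimension-free convergence rate of first-order methods for smooth geodesically convex optimization. After $k$ queries it is $LD^2\min\{\zeta/k^2,1/k\}$, where $L$ is the smoothness constant, $D/2$ bounds the initial distance to a minimizer, and $\zeta$ is the usual constant attached to a lower curvature bound. The rate is attained by an explicit momentum method that needs no upper curvature bound and no hypothesis on its iterates. On Hadamard manifolds, a variant attains it under arbitrary convex constraints. The matching lower bound holds for all randomized algorithms and comes from lifting Euclidean quadratics to hyperbolic space. We also find the optimal complexity for strongly convex objectives. This proves the smooth and the strongly convex cases of a conjecture of Criscitiello and Boumal.
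\end{abstract}

\section{Introduction}

The cost of minimizing a smooth convex function on $\R^n$ has been known for four decades. The momentum method of \citet{nesterov83} has error $O(1/k^2)$ after $k$ gradient evaluations, and in high dimension no method does better \citep{ny83}. Problems such as operator scaling and the computation of Karcher means become convex only when straight lines are replaced by the geodesics of a curved space. For these one wants to know both the best dependence on $k$ and the price of curvature.

An early answer was given by \citet{alimisis21}. For an $L$-smooth geodesically convex function on a domain of diameter $D$, their method with exact geodesic search satisfies
\begin{equation}\label{eq:source}
f(x_k)-f^*\le \frac{2\zeta LD^2}{k^2}+4\max\{\zeta-1,1-\delta\}\frac{\zeta LD^2}{k}.
\end{equation}
Here $\zeta\ge1$ and $\delta\le1$ come from a lower and an upper bound on the sectional curvature, and the iterates are assumed to stay in the domain. They asked whether the second term and this assumption can be avoided. Later work obtained $O(1/k^2)$ rates, but the known upper and lower bounds remained apart by powers of $\zeta$.

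We show that the first term of \eqref{eq:source} is the true rate, including its factor $\zeta$, whenever it is below the unaccelerated rate $LD^2/k$. Our contributions are as follows.
\begin{enumerate}
\item We give an explicit method with error $O(LD^2\min\{\zeta/k^2,1/k\})$. The curvature may have either sign, $\delta$ does not appear, and there are no logarithmic factors. The domain only has to contain the initial ball around a minimizer. On Hadamard manifolds we obtain the same rate on every closed convex domain (Theorem~\ref{thm:upper}).
\item We prove that this rate cannot be improved, for any $k$ and $\zeta$, even by randomized algorithms (Theorem~\ref{thm:lower} and Corollary~\ref{cor:minimax}). The hard functions are real-analytic and live on a hyperbolic space of dimension $8k+1$.
\item For $\mu$-strongly convex functions we show that the complexity of reaching relative accuracy $\theta$ is $\Theta\big(\sqrt{L/\mu}\,(\sqrt\zeta+\log(1/\theta))\big)$ (Theorem~\ref{thm:strong}).
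\end{enumerate}

\section{Related Work}

\paragraph{Accelerated gradient descent and restarts.}
Resetting the momentum is a familiar device in Euclidean space \citep{odonoghue15,su14}. It has been combined with frictionless dynamics \citep{teel19} and triggered by the amount of movement \citep{li22}. We use these ideas, together with the discrete energy of \citet{jin18}. Our constrained method corrects an inexact proximal step in the manner of \citet{monteiro13}.

\paragraph{Riemannian optimization.}
\citet{zhang16} analyzed gradient descent in terms of $\zeta$, and \citet{zhang18} obtained local acceleration under strong convexity. \citet{alimisis20} found that in continuous time a lower curvature bound is enough for an accelerated rate. In discrete time, \citet{mr22} achieved global acceleration in constant curvature. \citet{kim22} reached accuracy $\epsilon$ in $O(\zeta\sqrt{LD^2/\epsilon})$ steps on Hadamard manifolds, assuming bounded iterates. In positive curvature their constants also involve $\delta$. \citet{cb23} observed that on hyperbolic space this improves to $\tilde O(\sqrt{\zeta LD^2/\epsilon})$ under the same assumption. So the order of our upper bound was known, up to logarithms, in that setting.

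\citet{mrp23} removed the assumption on the iterates for a class of Hadamard manifolds, with $\tilde O(\zeta\sqrt{\zeta+LD^2/\epsilon})$ queries given a projection oracle. Their proximal approach, whose inner solves cost logarithmic factors, was developed further by \citet{mrrcp23}. Recently \citet{zhou26} gave an explicit $O(1/k^2)$ method for either sign of curvature, under essentially the same ball condition as ours. Its step size is at most of order $1/(\zeta L)$ and depends on $\delta$. Our momentum steps use the step size $1/(2L)$.

\paragraph{Lower bounds.}
\citet{hm21} and \citet{cb22} showed that negative curvature forces $\tilde\Omega(\zeta)$ queries. The closest earlier work is that of \citet{cb23}. For deterministic algorithms they proved the bounds $\tilde\Omega(\zeta+\zeta^{-1}\sqrt{LD^2/\epsilon})$ in the convex case and $\tilde\Omega(\zeta+\sqrt{L/\mu})$ in the strongly convex case. They conjectured that the right orders are $\sqrt{\zeta LD^2/\epsilon}$ and $\sqrt{\zeta L/\mu}$, and made a similar conjecture for nonsmooth Lipschitz functions. The Lipschitz case was settled for deterministic algorithms by \citet{wu26} and by \citet{c26}, who leaves the smooth case to future work. Our construction is different from theirs.

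We reduce to Euclidean quadratics, for which randomized lower bounds of the order we need are known \citep{dem26,shamir26}. The reduction requires a version in which the minimum value is disclosed and the error is a distance. We prove one, building on the idea of \citet{braverman20} that querying a Wishart matrix leaves a smaller Wishart matrix.

\section{Background}

\subsection{Preliminaries from Differential Geometry}

Let $M$ be a complete Riemannian manifold with distance $d$ and closed balls $B(x,r)$. We write $\exp_x$, $\log_x$ and $\Gamma_x^y$ for the exponential map, its inverse and parallel transport. We call an open set $A\subseteq M$ \emph{uniquely convex} if any two of its points are joined by exactly one geodesic segment in $A$, this segment is minimizing, and $d(\cdot,p)^2$ is smooth on $A$ for each $p\in A$. A Hadamard manifold (complete, simply connected and nonpositively curved) is itself uniquely convex.

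Suppose that the sectional curvature on $A$ is at least $-\kappa$, where $\kappa\ge0$. Put $\zeta_r=\sqrt\kappa\,r\coth(\sqrt\kappa\,r)$, and $\zeta_r=1$ if $\kappa=0$. This quantity is nondecreasing in $r$, and
\[
\max\{1,\sqrt\kappa\,r\}\le\zeta_r\le1+\sqrt\kappa\,r,\qquad \zeta_{sr}\le s\zeta_r\quad(s\ge1).
\]
Let $p\in A$, and let $\gamma:[0,1]\to A\cap B(p,r)$ be a geodesic of length $\ell$. By Hessian comparison \citep[Chapter~11]{lee18}, the function $\phi(t)=\frac12d(\gamma(t),p)^2$ satisfies $\phi'=-\ip{\log_\gamma p}{\dot\gamma}$ and $\phi''\le\zeta_r\ell^2$. Hence
\begin{equation}\label{eq:comp}
\phi(1)\le\phi(0)+\phi'(0)+\tfrac12\zeta_r\ell^2,\qquad
\phi'(1)\le\phi(1)-\phi(0)+\tfrac12\zeta_r\ell^2 .
\end{equation}

\subsection{Geodesic convexity}

A differentiable function $f$ is \emph{$\mu$-strongly convex} on $A$ if
\[
f(y)\ge f(x)+\ip{\grad f(x)}{\log_xy}+\tfrac\mu2d(x,y)^2\qquad(x,y\in A),
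\]
and \emph{convex} if this holds with $\mu=0$. It is \emph{$L$-smooth} on $A$ if $\|\grad f(x)-\Gamma_y^x\grad f(y)\|\le Ld(x,y)$ for $x,y\in A$. Smoothness gives the reverse of the displayed inequality, with $L$ in place of $\mu$.

A \emph{query} at $x$ returns $f(x)$ and $\grad f(x)$. An algorithm chooses each query point, and its output, as a measurable function of the earlier replies and a random seed.

\subsection{Basic Assumptions}

Throughout, $f$ is convex and $L$-smooth on $A$, and $x^*$ minimizes $f$ on $A$. We are given $p_0\in A$ and $R>0$ with $d(p_0,x^*)\le R$. We set
\[
f^*=f(x^*),\qquad D=2R,\qquad \zeta=\zeta_D .
\]
The letters $c$ and $C$ denote positive absolute constants. Our upper bounds hold under either of the following assumptions.

\begin{assumption}[either sign of curvature]\label{ass:ball}
The set $A$ is open and uniquely convex, has sectional curvature at least $-\kappa$, and contains $B(x^*,R)$.
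\end{assumption}

\begin{assumption}[constraints]\label{ass:constr}
The manifold $M$ is Hadamard with sectional curvature at least $-\kappa$. The set $A$ is closed and geodesically convex, and $f$ is differentiable near $A$.
\end{assumption}

Neither assumption refers to the iterates. The second allows $\grad f(x^*)\neq0$.

\section{The Restarted Momentum Algorithm}

To motivate the method, release a frictionless particle from rest, so that $\nabla_{\dot X}\dot X=-\grad f(X)$. Then $h=\frac12d(X,x^*)^2$ satisfies $\ddot h\le\zeta\|\dot X\|^2-(f(X)-f^*)$. While the gap exceeds $\epsilon$ and $\|\dot X\|^2\le\epsilon/(2\zeta)$, we have $\ddot h\le-\epsilon/2$, so the particle approaches $x^*$ and must soon reach this speed limit. At that moment $f$ has dropped by $\epsilon/(4\zeta)$, by conservation of energy. We then stop the particle and release it again.

Algorithm~\ref{alg:main} is a discrete version, with speed limit $\rho$. A phase is cut off as soon as its query budget is spent or it computes a point outside $A$. In particular, all queries lie in $A$.

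\begin{algorithm}[ht]
\caption{Restarted momentum}\label{alg:main}
\begin{algorithmic}[1]
\FOR{phases $i=1,2,\dots$}
\STATE $\epsilon_i=2^{-i-2}LR^2$, \quad $\rho=\max\big\{\sqrt{\epsilon_i/(6\zeta L)},\ \epsilon_i/(3LR)\big\}$, \quad $(x,u)=(p_{i-1},0)$
\REPEAT
\STATE $y=\exp_x(u)$, \quad $g=\grad f(y)$
\IF{$\|g\|\le2L\rho$}
\STATE $x^+=\exp_y(-g/(2L))$, \quad $u^+=-\log_{x^+}(x)$
\STATE if $\|u^+\|>\rho$, \emph{reset} $u^+=0$
\ELSE
\STATE $g'=\grad f(x)$, \quad $x^+=\exp_x(-L\rho^2g'/\|g'\|^2)$, \quad \emph{reset} $u^+=0$ \hfill (short step)
\ENDIF
\STATE $(x,u)=(x^+,u^+)$
\UNTIL{$\lceil62R/\rho\rceil$ queries have been made in this phase}
\STATE $p_i=$ the earliest query point of the phase whose value is within $\epsilon_i$ of the least value seen in the phase
\ENDFOR
\end{algorithmic}
\end{algorithm}

The momentum is always tangent to the geodesic through the last two iterates. For this reason the one-sided bounds \eqref{eq:comp} suffice and $\delta$ never enters. The iterates may drift away from $x^*$ once the gap is below $\epsilon_i$. The choice of $p_i$ discards that part of the phase, without knowledge of $f^*$.

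\paragraph{Constraints.}
Under Assumption~\ref{ass:constr}, replace $A$ by $A\cap B(p_0,R)$ and let $P_A$ be the metric projection onto it. Given $(x,u)$, put $y=\exp_x(u)$, $\hat y=P_A(y)$ and $g=\grad f(\hat y)$. Choose $x^+\in A$ such that
\begin{equation}\label{eq:vi}
\big\langle\log_{x^+}y-\tfrac1{2L}\Gamma_{\hat y}^{x^+}g,\ \log_{x^+}z\big\rangle\le0\qquad\text{for all }z\in A,
\end{equation}
and set
\begin{equation}\label{eq:mom}
u^+=-\log_{x^+}x-e,\qquad e=\tfrac1{2L}\big(\grad f(x^+)-\Gamma_{\hat y}^{x^+}g\big).
\end{equation}
A solution of \eqref{eq:vi} exists (Appendix~\ref{app:constr}), and finding it needs no further query. In $\R^n$ it is $P_A(y-g/(2L))$.

\begin{algorithm}[ht]
\caption{Restarted momentum with constraints}\label{alg:constr}
\begin{algorithmic}[1]
\STATE replace $p_0$ by the point $x^+$ that \eqref{eq:vi} gives for $(x,u)=(p_0,0)$
\FOR{phases $i=1,2,\dots$}
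\STATE $\epsilon_i=3\cdot2^{-i}LD^2$, \quad $\rho=\max\big\{\sqrt{\epsilon_i/(8\zeta L)},\ \epsilon_i/(3LD)\big\}$, \quad $(x,u)=(p_{i-1},0)$
\FOR{$\lceil17D/\rho\rceil$ steps}
\STATE compute $(x^+,u^+)$ from \eqref{eq:vi} and \eqref{eq:mom}
\STATE if $\max\{\|u^+\|,d(x^+,y)\}>\rho$, \emph{reset} $u^+=0$
\STATE $(x,u)=(x^+,u^+)$
\ENDFOR
\STATE $p_i=$ an iterate $x^+$ of the phase with the least value
\ENDFOR
\end{algorithmic}
\end{algorithm}

\section{Convergence Analysis}

\paragraph{Geodesically convex functions.}
Both methods output the last point $p_i$ that they have computed.

\begin{tcolorbox}
\begin{theorem}\label{thm:upper}
Run Algorithm~\ref{alg:main} under Assumption~\ref{ass:ball}, or Algorithm~\ref{alg:constr} under Assumption~\ref{ass:constr}. For every $k\ge1$, the output $\hat x$ after $k$ queries satisfies
\[
f(\hat x)-f^*\le C\min\left\{\frac{\zeta LD^2}{k^2},\ \frac{LD^2}{k}\right\}.
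\]
\end{theorem}
\end{tcolorbox}

The proofs are in Appendices~\ref{app:upper} and~\ref{app:constr}. In nonnegative curvature $\zeta=1$, and the bound has the Euclidean order.

\paragraph{Optimality.}
We use the model $\HH^{n+1}=\{(z,y):z\in\R^n,\ y>0\}$ of hyperbolic space, with metric $(\|dz\|^2+dy^2)/y^2$ and curvature $-1$. For $0<\tau\le1$, consider the quadratics
\begin{equation}\label{eq:Q}
Q(z)=(z-z^*)^\top H(z-z^*),\qquad \tau I\preceq H\preceq I .
\end{equation}
The key observation is that each of them lifts to a globally smooth convex function on $\HH^{n+1}$.

\begin{lemma}\label{lem:lift}
For $Q$ as in \eqref{eq:Q}, the function
\[
F(z,y)=\log\Big(1+\frac{Q(z)}{y^2}\Big)+\tau\log\cosh(\log y)
\]
vanishes at $(z^*,1)$ and satisfies, on all of $\HH^{n+1}$,
\[
\tfrac\tau2\sech^2(\log y)\,I\preceq\Hess F\preceq3I,\qquad F(z,y)\ge\tfrac\tau2\log\big(1+\|z-z^*\|^2\big).
\]
\end{lemma}

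We prove this in Appendix~\ref{app:lift}. One query to $Q$ answers one query to $F$. When $R$ is large, a hyperbolic ball of radius $R$ contains points $(z^*,1)$ with $\|z^*\|$ of order $e^R$. To bring $F$ well below $\tau R$, an algorithm must therefore locate $z^*$ to relative accuracy $e^{-\Omega(R)}$, which takes about $R/\sqrt\tau$ queries. Thus the factor $\log(1/\epsilon)$ of Euclidean linear convergence turns into the factor $\zeta$. Appendices~\ref{app:quad} and~\ref{app:lower} make this precise.

\begin{tcolorbox}
\begin{theorem}\label{thm:lower}
Let $k\ge1$, $L,R>0$ and $\kappa\ge0$. Let $M$ be the simply connected space of constant curvature $-\kappa$ and of any dimension at least $8k+1$, and let $p_0\in M$. For every randomized algorithm making $k$ queries, there is a real-analytic, convex, $L$-smooth $f:M\to\R$, with minimum $f^*=0$ attained in $B(p_0,R)$, such that with probability at least $4/5$ the output satisfies
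\[
f(\hat x)-f^*\ge c\min\left\{\frac{\zeta LD^2}{k^2},\ \frac{LD^2}{\zeta}\right\}.
\]
\end{theorem}
\end{tcolorbox}

For $k\ge\zeta$ this matches Theorem~\ref{thm:upper}. For $k<\zeta$ it is also sharp on hyperbolic space, because there every globally $L$-smooth convex function has $f(p_0)-f^*\le4LR^2/\zeta_R\le 2LD^2/\zeta$ \citep{cb23}. In particular, for $\epsilon\le cLD^2/\zeta$ the complexity on hyperbolic space is $\Theta(\sqrt{\zeta LD^2/\epsilon})$, as Criscitiello and Boumal conjectured. When only a lower curvature bound is prescribed, both terms of Theorem~\ref{thm:upper} are sharp.

\begin{corollary}\label{cor:minimax}
Consider unconstrained problems on all Hadamard manifolds with sectional curvature at least $-\kappa$. For every $k\ge1$, the smallest error that can be guaranteed with $k$ queries, either deterministically or with probability $1/2$, is $\Theta(LD^2\min\{\zeta/k^2,1/k\})$.
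\end{corollary}

\begin{proof}
The upper bound is Theorem~\ref{thm:upper}. For the lower bound, apply Theorem~\ref{thm:lower} with the value $\kappa'\in[0,\kappa]$ for which $\zeta_D$ equals $\min\{\zeta,k\}$.
\end{proof}

\paragraph{Geodesically strongly convex functions.}
Here the factor $\sqrt\zeta$ is paid only once, and does not multiply the logarithm of the accuracy. The proof is in Appendix~\ref{app:strong}.

\begin{tcolorbox}
\begin{theorem}\label{thm:strong}
Let $0<\mu\le L$, $0<\theta\le\frac12$ and $T=\sqrt{L/\mu}\,\big(\sqrt\zeta+\log(1/\theta)\big)$.
\begin{enumerate}
\item[(a)] Under Assumption~\ref{ass:ball} or~\ref{ass:constr}, if $f$ is $\mu$-strongly convex on $A$, then $CT$ queries suffice to find $\hat x$ with $f(\hat x)-f^*\le\theta\mu R^2$.
\item[(b)] Let $\kappa>0$, $L/\mu\ge C\zeta$, and let $k$ and $M$ be as in Theorem~\ref{thm:lower}. Suppose that an algorithm with $k$ queries reaches this accuracy with probability at least $1/2$ for every $f$ that is $\mu$-strongly convex on $M$, $L$-smooth on $B(p_0,3R)$ and minimized in $B(p_0,R)$. Then $k\ge cT$.
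\end{enumerate}
\end{theorem}
\end{tcolorbox}

The class in (b) is empty unless $L/\mu=\Omega(\zeta)$ \citep{hm21,cb23}, so the hypothesis on $L/\mu$ is necessary up to its constant.

\section{Discussion}

The second term of \eqref{eq:source} can be removed by a change of algorithm, while the first cannot be improved for $k\ge\zeta$. We close with the limits of these results.

\paragraph{Constants and implementation.}
The constants are large and have not been optimized: the proof for Algorithm~\ref{alg:main} gives $C=530^2$. We report no experiments and make no claim about practical speed. Algorithm~\ref{alg:main} uses only exponential maps, logarithms and a membership test for $A$. For Algorithm~\ref{alg:constr} we count queries and do not analyze the cost of solving \eqref{eq:vi}.

\paragraph{Further improvements.}
Our energy estimates use convexity between consecutive iterates, so they do not cover the weakly-quasi-convex functions also studied by \citet{alimisis21}. We do not treat general constraints in positive curvature. Finally, the lower bound uses hyperbolic spaces whose dimension grows with $k$. It does not determine the optimal rate in fixed dimension, or on other particular manifolds such as the positive definite matrices.

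\begin{thebibliography}{99}\small
\bibitem[Alimisis et~al.(2020)]{alimisis20} F.~Alimisis, A.~Orvieto, G.~B\'ecigneul, and A.~Lucchi. A continuous-time perspective for modeling acceleration in Riemannian optimization. \emph{AISTATS}, 2020.
\bibitem[Alimisis et~al.(2021)]{alimisis21} F.~Alimisis, A.~Orvieto, G.~B\'ecigneul, and A.~Lucchi. Momentum improves optimization on Riemannian manifolds. \emph{AISTATS}, 2021. arXiv:2002.04144.
\bibitem[Ba\v{c}\'ak(2014)]{bacak14} M.~Ba\v{c}\'ak. \emph{Convex Analysis and Optimization in Hadamard Spaces}. De Gruyter, 2014.
\bibitem[Braverman et~al.(2020)]{braverman20} M.~Braverman, E.~Hazan, M.~Simchowitz, and B.~Woodworth. The gradient complexity of linear regression. \emph{COLT}, 2020.
\bibitem[Criscitiello(2026)]{c26} C.~Criscitiello. Tight lower bounds for Lipschitz geodesically convex optimization on hyperbolic space. arXiv:2610.26815, 2026.
\bibitem[Criscitiello and Boumal(2022)]{cb22} C.~Criscitiello and N.~Boumal. Negative curvature obstructs acceleration for strongly geodesically convex optimization, even with exact first-order oracles. \emph{COLT}, 2022.
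\bibitem[Criscitiello and Boumal(2023)]{cb23} C.~Criscitiello and N.~Boumal. Curvature and complexity: Better lower bounds for geodesically convex optimization. \emph{COLT}, 2023. arXiv:2306.02959.
\bibitem[Derezi\'nski et~al.(2026)]{dem26} M.~Derezi\'nski, E.~N. Epperly, and R.~A. Meyer. The matrix-vector complexity of $Ax=b$. arXiv:2602.04842, 2026.
\bibitem[Halko et~al.(2011)]{hmt11} N.~Halko, P.-G. Martinsson, and J.~A. Tropp. Finding structure with randomness. \emph{SIAM Review}, 53(2), 2011.
\bibitem[Hamilton and Moitra(2021)]{hm21} L.~Hamilton and A.~Moitra. A no-go theorem for robust acceleration in the hyperbolic plane. \emph{NeurIPS}, 2021.
\bibitem[Jin et~al.(2018)]{jin18} C.~Jin, P.~Netrapalli, and M.~I. Jordan. Accelerated gradient descent escapes saddle points faster than gradient descent. \emph{COLT}, 2018.
\bibitem[Kim and Yang(2022)]{kim22} J.~Kim and I.~Yang. Accelerated gradient methods for geodesically convex optimization: Tractable algorithms and convergence analysis. \emph{ICML}, 2022.
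\bibitem[Lee(2018)]{lee18} J.~M. Lee. \emph{Introduction to Riemannian Manifolds}. Springer, second edition, 2018.
\bibitem[Li and Lin(2022)]{li22} H.~Li and Z.~Lin. Restarted nonconvex accelerated gradient descent: No more polylogarithmic factor in the $O(\epsilon^{-7/4})$ complexity. \emph{ICML}, 2022.
\bibitem[Mart\'inez-Rubio(2022)]{mr22} D.~Mart\'inez-Rubio. Global Riemannian acceleration in hyperbolic and spherical spaces. \emph{ALT}, 2022.
\bibitem[Mart\'inez-Rubio and Pokutta(2023)]{mrp23} D.~Mart\'inez-Rubio and S.~Pokutta. Accelerated Riemannian optimization: Handling constraints with a prox to bound geometric penalties. \emph{COLT}, 2023.
\bibitem[Mart\'inez-Rubio et~al.(2023)]{mrrcp23} D.~Mart\'inez-Rubio, C.~Roux, C.~Criscitiello, and S.~Pokutta. Accelerated methods for Riemannian min-max optimization ensuring bounded geometric penalties. arXiv:2305.16186, 2023.
\bibitem[Monteiro and Svaiter(2013)]{monteiro13} R.~D.~C. Monteiro and B.~F. Svaiter. An accelerated hybrid proximal extragradient method for convex optimization and its implications to second-order methods. \emph{SIAM J. Optim.}, 23(2), 2013.
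\bibitem[Nemirovski and Yudin(1983)]{ny83} A.~Nemirovski and D.~Yudin. \emph{Problem Complexity and Method Efficiency in Optimization}. Wiley, 1983.
\bibitem[Nesterov(1983)]{nesterov83} Y.~Nesterov. A method of solving a convex programming problem with convergence rate $O(1/k^2)$. \emph{Soviet Math. Dokl.}, 27, 1983.
\bibitem[O'Donoghue and Cand\`es(2015)]{odonoghue15} B.~O'Donoghue and E.~Cand\`es. Adaptive restart for accelerated gradient schemes. \emph{Found. Comput. Math.}, 15, 2015.
\bibitem[Shamir(2026)]{shamir26} O.~Shamir. A simple complexity lower bound for solving $Ax=b$. arXiv:2609.10874, 2026.
\bibitem[Su et~al.(2014)]{su14} W.~Su, S.~Boyd, and E.~Cand\`es. A differential equation for modeling Nesterov's accelerated gradient method. \emph{NeurIPS}, 2014.
\bibitem[Teel et~al.(2019)]{teel19} A.~R. Teel, J.~I. Poveda, and J.~Le. First-order optimization algorithms with resets and Hamiltonian flows. \emph{CDC}, 2019.
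\bibitem[Wu et~al.(2026)]{wu26} W.~Wu, H.~Zhang, C.~Zhang, Y.~Li, C.~Zheng, C.~Fang, H.~Li, and Z.~Lin. Geodesically convex optimization in hyperbolic space: Matching lower bounds. arXiv:2610.12184, 2026.
\bibitem[Zhang and Sra(2016)]{zhang16} H.~Zhang and S.~Sra. First-order methods for geodesically convex optimization. \emph{COLT}, 2016.
\bibitem[Zhang and Sra(2018)]{zhang18} H.~Zhang and S.~Sra. An estimate sequence for geodesically convex optimization. \emph{COLT}, 2018.
\bibitem[Zhou(2026)]{zhou26} D.~Zhou. Region-preserving accelerated gradient methods for geodesically convex optimization. arXiv:2610.41331, 2026.
\end{thebibliography}

\newpage
\appendix
\begin{center}\textbf{\Large Appendix: Proofs}\end{center}

We write $\Delta(x)=f(x)-f^*$ and $h(x)=\frac12d(x,x^*)^2$. Since $\grad h(x)=-\log_xx^*$, convexity gives
\begin{equation}\label{eq:cvx}
\ip{\grad f(x)}{\grad h(x)}\ge\Delta(x).
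\end{equation}
The resets divide each phase into \emph{runs}. Each run starts with $u=0$, and it is \emph{completed} if it ends with a reset.

\section{Proof of Theorem~\ref{thm:upper} for Algorithm~\ref{alg:main}}\label{app:upper}

Let $B=B(x^*,R)\subseteq A$.

\begin{lemma}\label{lem:segment}
Let $x\in B$, $v\in T_xM$ and $q=\ip{\grad h(x)}{v}$. Suppose that $v=0$ or $q+\frac\zeta2\|v\|^2<0$. Then $\gamma(t)=\exp_x(tv)$ lies in $B$ for $t\in[0,1]$, and $h(\gamma(1))\le h(x)+q+\frac\zeta2\|v\|^2$.
\end{lemma}

\begin{proof}
Let $v\ne0$. Since $q<0$, we have $h(\gamma(t))<h(x)$ for small $t>0$. Suppose that $t\le1$ is the first positive time at which $h(\gamma(t))=h(x)$. Then $\gamma([0,t])\subseteq B$, and \eqref{eq:comp} gives $h(\gamma(t))\le h(x)+t(q+\frac{t\zeta}2\|v\|^2)<h(x)$, a contradiction. So $\gamma$ stays in $B$, and \eqref{eq:comp} applies on $[0,1]$.
\end{proof}

Fix a phase and write $\epsilon=\epsilon_i$. We say that it is of \emph{type I} if $\rho=\sqrt{\epsilon/(6\zeta L)}$, and of \emph{type II} otherwise. In type I we have $\epsilon=6\zeta L\rho^2\le3LR\rho$. Together with $\zeta\ge2\sqrt\kappa R$, this gives
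\begin{equation}\label{eq:small}
\rho\le\frac R{2\zeta},\qquad \zeta_{2\rho}\le1+2\sqrt\kappa\,\rho\le\frac32 .
\end{equation}
In type II we have $\epsilon=3LR\rho$ and $\rho\le R/24$.

\begin{lemma}\label{lem:run}
Consider a run that starts at $x_0\in B$. As long as all its query points have $\Delta>\epsilon$, the following hold.
\begin{enumerate}
\item[(i)] Every point computed, including the next query point, lies in $B$.
\item[(ii)] If the run is completed, its final point has value at most $f(x_0)-L\rho^2/2$.
\item[(iii)] The run makes at most $5R/(3\zeta\rho)$ queries in type I, and at most two in type II.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Type I.} Let $(x_j,u_j)$ be the state at the start of iteration $j\ge0$ of the run, and let $q_j=\ip{\grad h(x_j)}{u_j}$. We show by induction that
\begin{equation}\label{eq:inv}
x_j\in B,\qquad\|u_j\|\le\rho,\qquad q_j\le-\tfrac32j\zeta\rho^2,\qquad f(x_j)+L\|u_j\|^2\le f(x_0).
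\end{equation}
This holds for $j=0$, since $u_0=0$. Assume it for $j$. By Lemma~\ref{lem:segment}, the segment from $x_j$ to $y=\exp_{x_j}(u_j)$ lies in $B$, and $h(y)\le h(x_j)+q_j+\frac12\zeta\rho^2$.

Suppose first that $\|g\|\le2L\rho$. The step $v=-g/(2L)$ has length at most $\rho$, and \eqref{eq:cvx} gives $\ip{\grad h(y)}{v}\le-\epsilon/(2L)=-3\zeta\rho^2$. By Lemma~\ref{lem:segment}, the segment from $y$ to $x^+$ lies in $B$, and
\begin{equation}\label{eq:hstep}
h(x^+)\le h(x_j)+q_j-2\zeta\rho^2 .
\end{equation}
Smoothness and then convexity yield
\[
f(x^+)\le f(y)-\frac3{8L}\|g\|^2\le f(x_j)-\ip{g}{\log_yx_j}-\frac3{8L}\|g\|^2 .
\]
The segment from $y$ to $x^+$ stays within $2\rho$ of $x_j$. So \eqref{eq:comp} with $p=x_j$, and \eqref{eq:small}, give
\[
Ld(x_j,x^+)^2\le L\|u_j\|^2+\ip{g}{\log_yx_j}+\frac3{8L}\|g\|^2 .
\]
Adding the last two displays, we get $f(x^+)+Ld(x_j,x^+)^2\le f(x_0)$. If $d(x_j,x^+)>\rho$, the run ends and (ii) holds. Otherwise $u_{j+1}$ is the final velocity of the geodesic from $x_j$ to $x_{j+1}=x^+$. This geodesic lies in $A\cap B(x^*,D)$, so \eqref{eq:comp} and \eqref{eq:hstep} give
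\[
q_{j+1}\le h(x_{j+1})-h(x_j)+\tfrac12\zeta\rho^2\le q_j-\tfrac32\zeta\rho^2 .
\]
This proves \eqref{eq:inv} for $j+1$.

Suppose next that $\|g\|>2L\rho$. Then $x_j$ is queried, and $\|g'\|>L\rho$ by smoothness. The short step $v=-L\rho^2g'/\|g'\|^2$ has length less than $\rho$, and by \eqref{eq:cvx},
\[
\ip{\grad h(x_j)}{v}+\frac\zeta2\|v\|^2\le\frac{L\rho^2}{\|g'\|^2}\Big(-\epsilon+\frac{\zeta L\rho^2}2\Big)<0 .
\]
So its segment lies in $B$. Smoothness gives $f(x^+)\le f(x_j)-L\rho^2+L\rho^2/2\le f(x_0)-L\rho^2/2$, and the run ends.

Finally, $q_j\ge-R\rho$, so \eqref{eq:inv} forces $j\le2R/(3\zeta\rho)$. The run therefore makes at most $2R/(3\zeta\rho)+2$ queries. By \eqref{eq:small} this is at most $5R/(3\zeta\rho)$.

\textbf{Type II.} By \eqref{eq:cvx}, the gradient $g$ at $x_0$ has norm greater than $\epsilon/R=3L\rho$. So the run consists of one short step, along $\gamma(t)=\exp_{x_0}(-tg/\|g\|)$ for $0\le t\le L\rho^2/\|g\|<\rho$. While $\gamma$ remains in $B$, convexity gives $\Delta(\gamma(t))\ge\Delta(x_0)-t\|g\|>\epsilon-L\rho^2$. Smoothness and \eqref{eq:cvx} then give
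\[
\|g\|\,(h\circ\gamma)'(t)=-\ip{\grad h(\gamma(t))}{\Gamma_{x_0}^{\gamma(t)}g}\le-\Delta(\gamma(t))+LtR\le-\epsilon+2LR\rho=-\epsilon/3 .
\]
Hence $\gamma$ cannot leave $B$. The decrease of $f$ follows from smoothness as before.
\end{proof}

\begin{lemma}\label{lem:phase}
If $p_{i-1}\in B$ and $\Delta(p_{i-1})\le4\epsilon_i$, then $p_i\in B$ and $\Delta(p_i)\le2\epsilon_i$.
\end{lemma}

\begin{proof}
Suppose that every query point of the phase has $\Delta>\epsilon$. By Lemma~\ref{lem:run}(i) the phase stays in $B$, so it spends its whole budget. Let $n$ be the number of runs that make a query. Each of them queries its starting point, so (ii) gives $\epsilon<4\epsilon-(n-1)L\rho^2/2$. That is, $n<1+6\epsilon/(L\rho^2)$. Hence $n<37\zeta$ in type I and $n<19R/\rho$ in type II. In both cases (iii) shows that fewer than $62R/\rho$ queries were made, a contradiction.

Let $\bar y$ be the first query point with $\Delta\le\epsilon$. By (i), all query points up to and including $\bar y$ lie in $B$. The least value seen in the phase lies in $[f^*,f^*+\epsilon]$. So $\Delta(p_i)\le2\epsilon$, and $\bar y$ is eligible to be $p_i$. Thus $p_i$ comes no later than $\bar y$, and $p_i\in B$.
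\end{proof}

Since $A$ is open, $\grad f(x^*)=0$, and so $\Delta(p_0)\le LR^2/2=4\epsilon_1$. By induction, Lemma~\ref{lem:phase} applies to every phase. Phase $i$ makes at most
\[
63R/\rho=63\min\big\{\sqrt{6\zeta LR^2/\epsilon_i},\ 3LR^2/\epsilon_i\big\}
\]
queries. Let $I$ be the first phase that is not finished within $k$ queries. Summing the two geometric series gives
\[
k\le530\min\big\{\sqrt{\zeta LR^2/\epsilon_I},\ LR^2/\epsilon_I\big\}.
\]
The output therefore satisfies $\Delta(p_{I-1})\le4\epsilon_I\le530^2LD^2\min\{\zeta/k^2,1/k\}$. \qed

\section{Proof of Theorem~\ref{thm:upper} for Algorithm~\ref{alg:constr}}\label{app:constr}

The set $A$ now lies in a closed ball of radius $R$, so its diameter is at most $D$. We use these standard facts about Hadamard manifolds \citep{bacak14,lee18}. The function $h$ is convex. The maps $P_A$ and $\log_x$ are $1$-Lipschitz. If $x=P_A(w)$, then $\ip{\log_xw}{\log_xz}\le0$ for all $z\in A$.

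\paragraph{Existence of the step.}
The map $z\mapsto P_A\big(\exp_z(\log_zy-\frac1{2L}\Gamma_{\hat y}^zg)\big)$ sends the ball continuously into $A$. By Brouwer's theorem it has a fixed point, and a fixed point satisfies \eqref{eq:vi}.

\paragraph{One step.}
Put $a=\log_{x^+}x$ and $b=\log_{x^+}y$. Then $\|e\|\le\frac12d(\hat y,x^+)\le\frac12\|b\|$ and $\|a-b\|\le d(x,y)=\|u\|$. Convexity and \eqref{eq:vi} give
\begin{equation}\label{eq:sub}
f(z)\ge f(x^+)+2L\ip{b+e}{\log_{x^+}z}\qquad(z\in A).
\end{equation}
Taking $z=x^*$, we get
\begin{equation}\label{eq:gap}
\Delta(x^+)\le2L\ip{b+e}{\grad h(x^+)}\le3LD\|b\| .
\end{equation}
Now take $z=x$, and use the identity $\|a+e\|^2-2\ip{b+e}{a}=\|a-b\|^2-\|b\|^2+\|e\|^2$. For $u^+=-a-e$, before any reset, we get
\begin{equation}\label{eq:energy}
f(x^+)+L\|u^+\|^2+\tfrac34L\|b\|^2\le f(x)+L\|u\|^2 .
\end{equation}
Summing \eqref{eq:energy} shows that each completed run lowers $f$ by at least $\frac34L\rho^2$.

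Consider a step without a reset, and put $q=\ip{\grad h(x)}{u}$ and $q^+=\ip{\grad h(x^+)}{u^+}$. Here $\|u\|,\|b\|\le\rho\le D$ and $\|a\|\le2\rho$. Convexity of $h$, the bounds \eqref{eq:comp} and $\zeta_{2D}\le2\zeta$ give
\begin{align*}
\ip{\grad h(x^+)}{b}&\le h(y)-h(x^+),\\
\ip{\grad h(x^+)}{-a}&\le h(x^+)-h(x)+2\zeta\rho^2,\\
h(y)&\le h(x)+q+\zeta\rho^2 .
\end{align*}
Since $u^+=(b-a)-(b+e)$, these inequalities and \eqref{eq:gap} imply
\begin{equation}\label{eq:qstep}
q^+\le q+3\zeta\rho^2-\frac{\Delta(x^+)}{2L}.
\end{equation}

\paragraph{One phase.}
The initial step uses one query, and by \eqref{eq:gap} it gives $\Delta(p_0)\le3LD^2=2\epsilon_1$. We claim that $\Delta(p_{i-1})\le2\epsilon_i$ implies $\Delta(p_i)\le\epsilon_i$. Suppose instead that all iterates $x^+$ of the phase have $\Delta>\epsilon=\epsilon_i$. Then fewer than $4\epsilon/(3L\rho^2)$ runs are completed.

If $\rho=\epsilon/(3LD)$, then \eqref{eq:gap} forces a reset at every step. So the phase has fewer than $4D/\rho$ steps, a contradiction.

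Otherwise $\epsilon=8\zeta L\rho^2$ and $\zeta\rho\le3D/8$. In this case there are fewer than $12\zeta$ runs. By \eqref{eq:qstep}, each step without a reset lowers $q$ by at least $\zeta\rho^2$. As $q$ starts at $0$ and is at least $-D\rho$, a run has at most $D/(\zeta\rho)+1\le11D/(8\zeta\rho)$ steps. So the phase has fewer than $17D/\rho$ steps, again a contradiction. This proves the claim.

Each step uses two queries. If $I$ is the first phase not finished within $k$ queries, summing the budgets gives $k\le C\min\{\sqrt{\zeta LD^2/\epsilon_I},\,LD^2/\epsilon_I\}$. The theorem follows because $\Delta(p_{I-1})\le2\epsilon_I$. \qed

\section{Proof of Lemma~\ref{lem:lift}}\label{app:lift}

Along a unit-speed geodesic of $\HH^{n+1}$, put $a=\dot z/y$ and $b=\dot y/y$. Then $\|a\|^2+b^2=1$, and the geodesic equations are $\dot a=ba$ and $\dot b=-\|a\|^2$. The vector $p=(z-z^*)/y$ therefore satisfies $\dot p=a-bp$ and $\ddot p=p$. Set
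\[
w=p^\top Hp=Q(z)/y^2,\qquad s=p^\top Ha,\qquad\sigma=a^\top Ha .
\]
Then $s^2\le w\sigma$ and $\tau\|a\|^2\le\sigma\le\|a\|^2$. Also $\dot w=2(s-bw)$ and $\ddot w=2(\sigma-2bs+b^2w)+2w$. Expanding $(1+w)\ddot w-\dot w^2$ and using $\|a\|^2+b^2=1$, we find
\begin{equation}\label{eq:second}
\big(\log(1+w)\big)''=\frac{2(\sigma+w\|a\|^2)}{1+w}+\frac{4(wb-s)(b+s)}{(1+w)^2}.
\end{equation}
The first term lies in $[2\sigma,2\|a\|^2]$. The second is at most $b^2$, because $4XY\le(X+Y)^2$. It is also at least $-\sigma$. Indeed, it vanishes if $w=0$, and for $w>0$ the inequality $4XY\ge-(X-Y)^2$ gives
\[
4(wb-s)\cdot w(b+s)\ge-(1+w)^2s^2\ge-(1+w)^2w\sigma .
\]
Hence \eqref{eq:second} lies in $[\tau\|a\|^2,2]$.

For $t=\log y$ we have $(\log\cosh t)''=b^2\sech^2t-\|a\|^2\tanh t\le1$. So $F''\le3$. Since $1-\tanh t\ge\frac12\sech^2t$, we also get
\[
F''\ge\tau\|a\|^2(1-\tanh t)+\tau b^2\sech^2t\ge\tfrac\tau2\sech^2t .
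\]

Clearly $F(z^*,1)=0$. Let $r=\|z-z^*\|$. We have $Q(z)\ge\tau r^2$, and $\log(1+\tau X)\ge\tau\log(1+X)$ for $X\ge0$. Therefore
\[
\frac{F(z,y)}\tau\ge\log\Big[\Big(1+\frac{r^2}{y^2}\Big)\frac{y^2+1}{2y}\Big]\ge\log\frac{y^2+1+r^2}{2y}\ge\frac12\log(1+r^2).
\]
This proves the lemma. \qed

\section{A lower bound for quadratics}\label{app:quad}

\begin{proposition}\label{prop:quad}
There is an absolute constant $c_0\in(0,\frac18]$ with the following property. Let $k\ge1$, $n\ge8k$ and $2\le\nu\le8k$ be integers, let $\varrho>0$, and put $\tau=(c_0\nu/k)^2$. For every randomized algorithm making $k$ queries on $\R^n$, there is a quadratic \eqref{eq:Q} with $\|z^*\|\le\varrho$ such that, with probability at least $4/5$, the output satisfies
\[
\|\hat z-z^*\|\ge c_0\,\varrho\,e^{-5\nu}.
\]
\end{proposition}

We hide $(z^*,1)$ in the kernel of a random matrix. Let $E$ be a Euclidean space of dimension $N$, and let $\ell\in E\setminus\{0\}$. Define the law $\mathcal P(E,\ell)$ of a pair $(v,W)$ as follows. The unit vector $v\in E$ has density proportional to $|\ip{\ell}{v}|^\nu$ on the sphere. Given $v$, we set $W=Y^\top Y$, where $Y$ has $N+\nu$ independent rows, each a standard Gaussian vector in $v^\perp$. This family of laws is preserved by a matrix-vector query.

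\begin{lemma}\label{lem:query}
Let $(v,W)\sim\mathcal P(E,\ell)$ with $N\ge5$. Fix a unit vector $w\in E$ and let $E'=w^\perp$. Write $v=(tw+v')/\sqrt{1+t^2}$, where $v'\in E'$ is a unit vector, and put
\[
\alpha=\ip{w}{Ww},\qquad W'=W-\frac{(Ww)(Ww)^\top}\alpha,\qquad \ell'=\ell-\frac{\ip{\ell}{w}}\alpha Ww .
\]
Then $\E t^2\le(\nu+1)/(N-4)$. Moreover $W'w=0$, almost surely $\ell'\in E'\setminus\{0\}$, and the conditional law of $(v',W')$ given $Ww$ is $\mathcal P(E',\ell')$.
\end{lemma}

\begin{proof}
We can write $v=G/\|G\|$, where $G$ has density proportional to $|\ip{\ell}{G}|^\nu e^{-\|G\|^2/2}$. The component of $G$ along $\ell$ is symmetric and its square has law $\chi^2_{\nu+1}$. The component in $\ell^\perp$ is an independent standard Gaussian. Hence $\E\ip{G}{w}^2\le\nu+1$. Let $G_0$ be the projection of $G$ onto a subspace of dimension $N-2$ orthogonal to $\ell$ and $w$. Then $t^2\le\ip{G}{w}^2/\|G_0\|^2$, the numerator and denominator are independent, and $\E\|G_0\|^{-2}=1/(N-4)$. This proves the first claim.

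Let $m=N+\nu$. Given $v$, we can write $Y=\eta(w-tv')^\top+Z$. Here $\eta\sim\mathcal N(0,I_m/(1+t^2))$, and $Z$ is independent of $\eta$, with independent standard Gaussian rows in $\{w,v'\}^\perp$. Then
\[
\alpha=\|\eta\|^2,\qquad\beta:=Ww-\alpha w=-t\alpha v'+\xi,\qquad W'=Z^\top\Big(I-\frac{\eta\eta^\top}\alpha\Big)Z,
\]
where $\xi=Z^\top\eta$. Given $(v,\eta)$, the vector $\xi$ is Gaussian on $\{w,v'\}^\perp$ with covariance $\alpha I$. The matrix $W'$ is independent of $\xi$, and is distributed as $\tilde Y^\top\tilde Y$, where $\tilde Y$ has $m-1=\dim E'+\nu$ standard Gaussian rows in $\{w,v'\}^\perp$. So $W'$ has the required law given $(v',Ww)$.

It remains to find the law of $v'$ given $(\alpha,\beta)$. In the coordinates $(t,v')$, the uniform measure on the sphere is proportional to $(1+t^2)^{-N/2}dt\,dv'$. So the joint density of $(v',t,\alpha,\xi)$ is proportional to
\[
\frac{|\ip{\ell}{tw+v'}|^\nu}{(1+t^2)^{(N+\nu)/2}}\ \cdot\ (1+t^2)^{m/2}\alpha^{m/2-1}e^{-\alpha(1+t^2)/2}\ \cdot\ \alpha^{-(N-2)/2}e^{-\|\xi\|^2/(2\alpha)} .
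\]
The powers of $1+t^2$ cancel. For fixed $(v',\alpha)$, the map $(t,\xi)\mapsto\beta$ is a linear bijection onto $E'$ with Jacobian $\alpha$. We have $\|\beta\|^2=t^2\alpha^2+\|\xi\|^2$ and $t=-\ip{\beta}{v'}/\alpha$, so that $\ip{\ell}{tw+v'}=\ip{\ell'}{v'}$. The joint density of $(v',\alpha,\beta)$ is therefore proportional to
\[
|\ip{\ell'}{v'}|^\nu\,\alpha^{\nu/2-1}e^{-\alpha/2-\|\beta\|^2/(2\alpha)} .
\]
The vector $\ell'\in E'$ depends only on $(\alpha,\beta)$, and the density vanishes where $\ell'=0$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:quad}]
We may take $n=8k$, since further coordinates can be given a known identity block in $H$ and zeros in $z^*$. Draw $(v,W)\sim\mathcal P(\R^{n+1},e_{n+1})$, and define $z_0$ by requiring $(z_0,1)$ to be parallel to $v$. Let $H_0$ be the upper left $n\times n$ block of $W$. Since $Wv=0$,
\[
Q_0(z):=(z,1)^\top W(z,1)=(z-z_0)^\top H_0(z-z_0).
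\]
The vector $W(z,1)$ determines the value and the gradient of $Q_0$ at $z$.

\textbf{Step 1: $z_0$ stays hidden.}
Consider any algorithm that makes $k$ queries to $Q_0$. Condition on its seed, and treat its output $\hat z_0$ as query number $k+1$. Start from $(E_0,v_0,W_0)=(\R^{n+1},v,W)$. If query $j$ is at $z$, let $w_j$ be the normalized projection of $(z,1)$ onto $E_{j-1}$. If this projection is zero, choose a unit vector of $E_{j-1}$ by a fixed rule. Reveal $W_{j-1}w_j$, and let $t_j,E_j,v_j,W_j$ be the objects $t,E',v',W'$ of Lemma~\ref{lem:query}, with $W_j$ extended by zero on $E_j^\perp$.

The earlier revealed vectors determine $W-W_{j-1}$. Together with the new one they determine $W(z,1)$, and so the reply. By induction, given the first $j$ revealed vectors, $(v_j,W_j)$ has law $\mathcal P(E_j,\ell_j)$ for a known vector $\ell_j$. For $j\le k+1$ we have $\dim E_{j-1}-4\ge7k-3\ge4k$, so $\E t_j^2\le(\nu+1)/(4k)$.

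Let $\Pi$ be the orthogonal projection onto $E_{k+1}$. Then $\|\Pi v\|^{-2}=\prod_{j\le k+1}(1+t_j^2)$, and so
\[
\E\log\|\Pi v\|^{-2}\le\frac{(k+1)(\nu+1)}{4k}\le\nu .
\]
By Markov's inequality, $\|\Pi v\|\ge e^{-5\nu}$ with probability at least $0.9$. Since $\Pi(\hat z_0,1)=0$, on this event
\begin{equation}\label{eq:far}
\|\hat z_0-z_0\|\ge\|\Pi(z_0,1)\|\ge e^{-5\nu}\|z_0\| .
\end{equation}

\textbf{Step 2: conditioning of $H_0$.}
The variable $\|z_0\|^2$ is the ratio of independent $\chi^2_n$ and $\chi^2_{\nu+1}$ variables. Hence
\[
\E\|z_0\|^2=\frac n{\nu-1},\qquad\E\|z_0\|^{-2}=\frac{\nu+1}{n-2}.
\]
Given $v$, the first $n$ coordinates of a row of $Y$ have covariance $\Sigma=(I+z_0z_0^\top)^{-1}$. So $H_0=\Sigma^{1/2}S\Sigma^{1/2}$, where $S=X^\top X$ and $X$ is an $m\times n$ standard Gaussian matrix independent of $z_0$, with $m=n+1+\nu\le3n$. It follows that
\[
\|H_0\|\le\|S\|,\qquad\|H_0^{-1}\|=\|S^{-1/2}\Sigma^{-1}S^{-1/2}\|\le\|S^{-1}\|+z_0^\top S^{-1}z_0 .
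\]
For $n\ge2$ and $m-n\ge2$, Propositions~10.1 and~10.2 of \citet{hmt11} give
\[
\E\|S\|^{1/2}\le\sqrt m+\sqrt n,\qquad\E\|S^{-1}\|^{1/2}\le\frac{e\sqrt m}{m-n},\qquad\E\operatorname{tr}S^{-1}=\frac n{m-n-1}.
\]
By rotation invariance $\E S^{-1}=I/\nu$, so $\E z_0^\top S^{-1}z_0=n/(\nu(\nu-1))$. Apply Markov's inequality to $\|z_0\|^{\pm2}$, $\|S^{\pm1}\|^{1/2}$ and $z_0^\top S^{-1}z_0$. This gives an absolute constant $C_1\ge1$ such that, with probability at least $0.9$,
\begin{equation}\label{eq:good}
\frac{\nu^2}{C_1n}I\preceq H_0\preceq C_1nI,\qquad\frac n{C_1\nu}\le\|z_0\|^2\le\frac{C_1n}\nu .
\end{equation}

\textbf{Step 3: rescaling.}
Put $c_0=1/(8C_1)$, $\lambda=\varrho\sqrt{\nu/(C_1n)}$ and $Q(z)=\lambda^2Q_0(z/\lambda)/(C_1n)$. Then $H=H_0/(C_1n)$ and $z^*=\lambda z_0$. On the event \eqref{eq:good}, we have $\tau I\preceq H\preceq I$ and $\varrho/C_1\le\|z^*\|\le\varrho$. Extend the given algorithm arbitrarily to replies that no admissible quadratic produces. The rescaling is deterministic, so running it on $Q$ defines an algorithm for $Q_0$ with output $\hat z/\lambda$. The events \eqref{eq:far} and \eqref{eq:good} hold together with probability at least $4/5$. By averaging, there is a fixed instance satisfying \eqref{eq:good} for which \eqref{eq:far} holds with probability at least $4/5$ over the seed.
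\end{proof}

\section{Proof of Theorem~\ref{thm:lower}}\label{app:lower}

If $\kappa=0$, take $p_0=0$ and $f=\frac L2Q$, and apply Proposition~\ref{prop:quad} with $\nu=2$ and $\varrho=R$. With probability at least $4/5$, the error is at least $\frac12L\tau c_0^2e^{-20}R^2\ge cLD^2/k^2$.

Let $\kappa>0$. Rescaling the metric preserves $LD^2$ and $\zeta$, so we may assume $M=\HH^{n+1}$ with $n\ge8k$. By homogeneity we may also assume $p_0=(0,\cosh R)$. Set
\[
\varrho=\sinh R,\qquad\nu=\min\{8k,\ 2+\lfloor R/10\rfloor\},\qquad\tau=(c_0\nu/k)^2 .
\]
For a quadratic \eqref{eq:Q} with $\|z^*\|\le\varrho$, let $f=\frac L3F$. This function is real-analytic. By Lemma~\ref{lem:lift} it is convex and $L$-smooth, and it has minimum $0$ at $x^*=(z^*,1)$. Moreover
\[
\cosh d(p_0,x^*)=\frac{\|z^*\|^2+\cosh^2R+1}{2\cosh R}\le\cosh R .
\]

The value and gradient of $f$ at $(z,y)$ are known functions of $y$, $Q(z)$ and $\nabla Q(z)$. So an algorithm for $f$ with output $\hat x=(\hat z,\hat y)$ defines an algorithm for $Q$ with output $\hat z$ and the same number of queries. Take the quadratic that Proposition~\ref{prop:quad} provides for it. With probability at least $4/5$,
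\[
f(\hat x)\ge\frac{L\tau}6\log\big(1+c_0^2e^{-10\nu}\sinh^2R\big)\ge\frac{c_0^2e^{-20}}6\,L\tau\log\big(1+e^{-R}\sinh^2R\big).
\]
The second inequality uses $10\nu\le20+R$ and the concavity of the logarithm.

The function $R\mapsto\zeta_{2R}R^{-2}\log(1+e^{-R}\sinh^2R)$ is continuous and positive, with limit $1$ at zero and limit $2$ at infinity. So the last logarithm is at least $cR^2/\zeta$. Finally, $\zeta\le1+2R$ gives $\nu\ge\min\{k,\zeta\}/20$, and hence $\tau\ge c\min\{1,\zeta^2/k^2\}$. Multiplying these two bounds proves the theorem. \qed

\section{Proof of Theorem~\ref{thm:strong}}\label{app:strong}

\paragraph{Part (a).}
For $j=0,1,\dots$, apply Theorem~\ref{thm:upper} with radius $R_j=2^{-j}R$, starting from the previous output, with enough queries to guarantee error $\mu R_j^2/8$. Strong convexity gives $\frac\mu2d(x,x^*)^2\le\Delta(x)$, so the new output is within $R_{j+1}$ of $x^*$. Since $\zeta_{2R_j}\le1+2^{-j}\zeta$, stage $j$ costs $O\big(\sqrt{L/\mu}\,(1+2^{-j/2}\sqrt\zeta)\big)$ queries. After $O(\log(1/\theta))$ stages the error is at most $\theta\mu R^2$. The total cost is $O(T)$.

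\paragraph{Part (b), the curvature term.}
Let $f$ be convex and $(L/2)$-smooth on $M$, with a minimizer $x^*\in B(p_0,R)$. Put $G=f+\frac\mu2d(\cdot,p_0)^2$. This function is $\mu$-strongly convex. It is $L$-smooth on $B(p_0,3R)$, because $\mu\zeta_{3R}\le\frac32\mu\zeta\le L/2$. Since $f\ge f^*$ and $\min G\le G(x^*)\le f^*+\mu R^2/2$, the minimizer of $G$ lies in $B(p_0,R)$. Moreover, $G(\hat x)-\min G\le\theta\mu R^2$ implies $f(\hat x)-f^*\le\mu R^2$.

One query to $f$ answers one query to $G$. So Theorem~\ref{thm:lower} gives $\mu\ge cL\min\{\zeta/k^2,1/\zeta\}$. If the constant in $L/\mu\ge C\zeta$ is large enough, then $\mu<cL/\zeta$, and we conclude that
\begin{equation}\label{eq:first}
k\sqrt{\mu/L}\ge c\sqrt\zeta .
\end{equation}

\paragraph{Part (b), the accuracy term.}
Rescale so that $\kappa=1$. Let $r=\min\{R,1\}$, and take
\[
p_0=(0,\cosh r),\qquad\varrho=\sinh r,\qquad\nu=1+\big\lceil c_0^{-1}k\sqrt{200\mu/L}\,\big\rceil .
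\]
For $C$ large enough we have $2\le\nu\le2k$. Also $\tau=(c_0\nu/k)^2\ge200\mu/L$. For a quadratic \eqref{eq:Q} with $\|z^*\|\le\varrho$, put
\[
G=\frac L6F+\mu\max\{s-1,0\}^2,\qquad s=d(\cdot,p_0).
\]
As in Appendix~\ref{app:lower}, the point $(z^*,1)$ is within $r\le1$ of $p_0$. So it minimizes $G$, with value $0$.

The second summand of $G$ is convex and continuously differentiable. For $s>1$, its Hessian has eigenvalues $2\mu$ and $2\mu(s-1)\coth s$. These are at most $3\mu\zeta\le L/2$ when $s\le3R$, and at least $\mu$ when $s\ge3/2$. When $s\le3/2$ we have $|\log y|\le2$, because $\log y$ is $1$-Lipschitz. There Lemma~\ref{lem:lift} gives
\[
\tfrac L6\Hess F\succeq\tfrac1{12}L\tau\sech^2(2)\,I\succeq\mu I .
\]
So $G$ is $\mu$-strongly convex on $M$ and $L$-smooth on $B(p_0,3R)$.

One query to $Q$ answers one query to $G$. By Proposition~\ref{prop:quad} and Lemma~\ref{lem:lift}, there is a $Q$ for which, with probability at least $4/5$,
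\[
G(\hat x)\ge\frac{L\tau}{12}\log\big(1+c_0^2r^2e^{-10\nu}\big)\ge\mu c_0^2r^2e^{-10\nu}.
\]
The algorithm succeeds with probability at least $1/2$, so the right side is at most $\theta\mu R^2$. Since $R/r\le\zeta$, we obtain
\[
\log(1/\theta)\le10\nu+2\log(\zeta/c_0)\le C\big(k\sqrt{\mu/L}+\sqrt\zeta\big).
\]
Together with \eqref{eq:first}, this gives $\sqrt\zeta+\log(1/\theta)\le Ck\sqrt{\mu/L}$, that is, $k\ge cT$. \qed

\end{document}
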